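# Tensor tomography on compact symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact Riemannian symmetric space $M$ and every $m\ge1$, we decide whether all symmetric $m$-tensors that integrate to zero over the closed geodesics are potential. This holds unless $M$ has a simply connected direct factor with restricted root system $C_r$ and $m\ge 2r-1$. In particular, $M$ is infinitesimally rigid in the sense of Gasqui and Goldschmidt if and only if it has no sphere of dimension at least two as a direct factor.

## 1. Introduction

Let $M$ be a compact connected Riemannian symmetric space. Let $\mathcal S^m$ be the space of smooth complex symmetric covariant $m$-tensors, viewed as functions on $TM$. The symmetrized covariant derivative $D:\mathcal S^{m-1}\to\mathcal S^m$ is differentiation along the geodesic flow.

A tensor has *zero energy* if its integral over every closed geodesic vanishes. These tensors form the kernel $\mathcal Z^m$ of the X-ray transform, which contains the *potential* tensors $D\mathcal S^{m-1}$. The tensor tomography problem asks whether
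$$\mathcal N^m(M)=\mathcal Z^m/D\mathcal S^{m-1}$$
vanishes. If $\mathcal N^2(M)=0$, then $M$ is called *infinitesimally rigid*. Deciding which symmetric spaces are infinitesimally rigid is one of the two problems studied in the monograph [GG].

### Previous results

The scalar case is well understood [H3, KTV, I2]. For $m\geq1$, the best results known to me are the following.

- **All orders.** $\mathcal N^m=0$ for all $m$ on flat tori (see [I1]), on $\mathbb RP^n$ (Bailey–Eastwood [BE], following work of Michel and Estezet), and on $\mathbb CP^n$, $n\ge2$ (Eastwood–Goldschmidt [EG]).
- **Orders one and two.** Projective spaces other than spheres are infinitesimally rigid (Michel [Mi], Tsukamoto [T]). Gasqui and Goldschmidt proved infinitesimal rigidity for complex quadrics of dimension at least three, for Grassmannians, and for certain products. They also proved analogous results for one-forms. See [GG].
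- **Spheres.** On $S^n$, $n\ge2$, tensors that are odd under the antipodal map give classical counterexamples.

These results treat one family at a time. To my knowledge no classification was known even for $m=2$, and no irreducible space of rank at least two had been treated in all orders.

### The new result

Say that a compact symmetric space is *of type C* if it is simply connected and irreducible, with restricted root system $C_r$, $r\ge1$. Here $C_1=A_1$ and $C_2=B_2$. By Cartan's classification [H1, Ch. X], these are the following spaces.

| Space | Rank |
|---|---|
| $S^n$, $n\ge2$ | $1$ |
| $SO(n+2)/(SO(n)\times SO(2))$, $n\ge3$ | $2$ |
| $E_7/(E_6\cdot U(1))$ | $3$ |
| $Sp(r)$, $\ Sp(r)/U(r)$, $\ SO(4r)/U(2r)$, $\ \mathrm{Gr}_r(\mathbb C^{2r})$, $\ \mathrm{Gr}_r(\mathbb H^{2r})$ | $r$ |

Let $r(M)$ be the least rank of a space $M_1$ of type C such that $M$ is globally isometric to a product $M_1\times M'$, where $M'$ may be a point. Put $r(M)=\infty$ if there is no such factor.

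**Theorem.** *Let $M$ be a compact connected Riemannian symmetric space and let $m\ge1$.*

**(a)** *If $m\le 2r(M)-2$, then $\mathcal N^m(M)=0$.*

**(b)** *If $m\ge 2r(M)-1$, then $\mathcal N^m(M)\ne0$.*

**(c)** *If $r(M)\ge2$, then $\mathcal N^m(M)$ is finite-dimensional.*

**Corollary.**

1. *$M$ is infinitesimally rigid if and only if no sphere $S^n$, $n\ge2$, is a direct factor of $M$. The same condition is necessary and sufficient for all zero-energy one-forms to be exact.*
2. *On every irreducible compact symmetric space outside the table, zero-energy tensors of all orders $m\ge1$ are potential. This includes $\mathbb HP^n$ for $n\ge2$, the Cayley plane, and all compact simple Lie groups not isomorphic to some $Sp(r)$.*

By averaging the potential over the sheets, (a) also holds on every manifold finitely covered by $M$.

### Method

We start from the idea used by Ilmavirta and Uhlmann for periodic slabs [IU], and by Ilmavirta for tori [I1]. On a flat torus, zero energy forces each Fourier coefficient, which is a polynomial in the velocity, to vanish on a hyperplane. Division by the corresponding linear form gives the potential.

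Doing this on all maximal flats of $M$ at once gives a potential that is rational in the velocity, with possible poles at singular velocities. We remove the poles by subtracting rational first integrals of the geodesic flow. This succeeds except along the long-root walls of factors of type C. There, an $\mathfrak{sl}_2$ argument shows that a pole forces $m\ge2r-1$.

## 2. Notation and standard facts

Write $M=U/K_0$, where $U$ is compact and connected with an involution $\theta$, and $(U^\theta)^\circ\subset K_0\subset U^\theta$. Let $o$ be the base point. Write $\mathfrak u=\mathfrak k_0\oplus\mathfrak p_0$, and let $\mathfrak a_0\subset\mathfrak p_0$ be maximal abelian. The complexifications are $G,K,\mathfrak g,\mathfrak k,\mathfrak p,\mathfrak a$. We write all actions, including the adjoint action of $G$, by juxtaposition. Subscripts such as $G_x$ and $\mathfrak p_x$ denote centralizers.

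Let $\Sigma\subset\mathfrak a^*$ be the restricted root system, $W$ its Weyl group, and $\mathfrak a_{\rm reg}$ the complement of the root hyperplanes. Put
$$A=\exp\mathfrak a,\qquad Z=Z_K(\mathfrak a),\qquad L=Z_G(\mathfrak a).$$
Then $L=Z^\circ A$, $K=K^\circ(K\cap A)$ and $W=N_K(\mathfrak a)/Z$. For $a=\exp Y$ and a weight $\lambda$, write $a^\lambda=e^{\lambda(Y)}$. The group
$$A_2=\{a\in A: a^\alpha=\pm1\text{ for all }\alpha\in\Sigma\}$$
normalizes $K$ and preserves $\mathfrak p$.

The lattice $\Gamma=\{Y\in\mathfrak a_0:\exp Y\in K_0\}$ is $W$-invariant. For every root $\alpha$ we have $\alpha(\Gamma)\subset\pi i\mathbb Z$ and $\pi i\alpha^\vee\in\Gamma$. If $M$ is simply connected, the vectors $\pi i\alpha^\vee$ generate $\Gamma$ [H1, Ch. VII, §8].

**Definition.** An indivisible root $\alpha$ is *good* if $\alpha(\Gamma)=\pi i\mathbb Z$. Otherwise $\alpha(\Gamma)=2\pi i\mathbb Z$, and $\alpha$ is *bad*.

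We use the following results of Kostant and Rallis [KR], valid for reductive $\mathfrak g$.

**(K1)** Restriction identifies $R=\mathbb C[\mathfrak p]^K$ with the polynomial ring $\mathbb C[\mathfrak a]^W$. Moreover $\mathbb C[\mathfrak p]=R\otimes\mathcal H$ for a graded $K$-submodule $\mathcal H$. We write $\chi:\mathfrak p\to\mathfrak a/W$ for the quotient map.

**(K2)** The Jordan components of $x\in\mathfrak p$ lie in $\mathfrak p$. The semisimple component is $K^\circ$-conjugate into $\mathfrak a$ and has the same image under $\chi$ as $x$.

**(K3)** Call $x\in\mathfrak p$ *regular* if $\dim\mathfrak p_x=\dim\mathfrak a$, or equivalently $\dim\mathfrak g_x=\dim L$. The regular elements form an open set on which $\chi$ is a submersion. Every fibre of $\chi$ is reduced, and its regular elements form one dense $KA_2$-orbit.

**(K4)** Suppose $\Sigma\neq\emptyset$. A regular nilpotent $e\in\mathfrak p$ lies in an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ with $h\in\mathfrak k$ and $e^-\in\mathfrak p$. The element $h$ is $G$-conjugate to the element $h_0\in\mathfrak a\cap[\mathfrak g,\mathfrak g]$ on which all simple restricted roots equal $2$.

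**(K5)** If $\mathfrak g$ is semisimple, it has a $\theta$-stable semisimple subalgebra with Cartan subalgebra $\mathfrak a$ whose roots are the indivisible roots of $\Sigma$. See [KR, Prop. 23] or [GPR, §2].

When $\Sigma=\emptyset$ we take $e=h_0=0$.

## 3. Fourier analysis on the flats

Fix a finite-dimensional $U$-module $V$, which is then also a $G$-module. Let $\mathcal F=\bigoplus\mathcal F_m$ be the space of $K$-equivariant polynomial maps $\mathfrak p\to V$. By (K1), it is a free graded $R$-module of finite rank. Define an $R$-linear operator on $\mathcal F$ by
$$(Xf)(x)=x\,f(x).$$

Let $\delta\in R$ restrict to $\prod_{\alpha\in\Sigma}\alpha$ on $\mathfrak a$. We record three facts.

**(F1)** Let $\xi\in\mathfrak a/W$ have maximal ideal $\mathfrak m_\xi\subset R$. Then $f\in\mathcal F$ vanishes on $\chi^{-1}(\xi)$ if and only if $f\in\mathfrak m_\xi\mathcal F$. This holds because the fibre is reduced.

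**(F2)** Restriction identifies $\mathcal F[1/\delta]$ with the $N_K(\mathfrak a)$-equivariant regular maps $\mathfrak a_{\rm reg}\to V$. This holds because $\{\delta\ne0\}\cong K\times_{N_K(\mathfrak a)}\mathfrak a_{\rm reg}$.

**(F3)** For $a\in A_2$, the formula $(T_af)(x)=a f(a^{-1}x)$ defines an $R$-linear automorphism of $\mathcal F$ commuting with $X$. On $\mathfrak a$ it is given by $T_af=af$.

Write $f|_{\mathfrak a}=\sum_\lambda f_\lambda$, where $f_\lambda$ takes values in the $\mathfrak a$-weight space $V_\lambda$. Call $f$ *divisible* if the zero-weight component vanishes and $\lambda$ divides $f_\lambda$ for each $\lambda\ne0$.

**Lemma 1.** *Let $m\ge1$. The $U$-finite vectors are dense in $\mathcal N^m(M)$, and*
$$\operatorname{Hom}_U(V^*,\mathcal N^m(M))\cong\{f\in\mathcal F_m:f\text{ is divisible}\}/X\mathcal F_{m-1}.$$

*Proof.* The operator $D$ has injective symbol, so $\mathcal S^m=D\mathcal S^{m-1}\oplus\ker D^*$. Thus $\mathcal N^m$ is isomorphic to the closed invariant subspace $\mathcal Z^m\cap\ker D^*$. Density follows from the Peter–Weyl theorem.

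Frobenius reciprocity identifies $\mathcal F_m$ with $\operatorname{Hom}_U(V^*,\mathcal S^m)$. The map attached to $f$ sends $\zeta\in V^*$ to the tensor
$$g_*v\longmapsto\langle\zeta,gf(v)\rangle\qquad(g\in U,\ v\in\mathfrak p_0=T_oM).$$
The geodesic flow sends $g_*v$ to $(g\exp tv)_*v$, so $D$ corresponds to $X$. A $U$-map $V^*\to D\mathcal S^{m-1}$ lifts to a $U$-map into $\mathcal S^{m-1}$, by averaging a linear lift. It remains to show that zero energy corresponds to divisibility.

The closed geodesics are $t\mapsto g\exp(tY)o$, $0\le t\le1$, with $g\in U$ and $Y\in\Gamma\setminus0$. The map $f|_{\mathfrak a}$ takes values in $V^Z$, and $\exp\Gamma\subset Z$. Hence $\lambda(\Gamma)\subset2\pi i\mathbb Z$ whenever $f_\lambda\ne0$. Therefore
$$\int_0^1\exp(tY)f(Y)\,dt=\sum_{\lambda(Y)=0}f_\lambda(Y).$$

So all tensors attached to $f$ have zero energy if and only if each $f_\lambda$ vanishes on $\Gamma\cap\ker\lambda$. Vanishing at $Y=0$ is automatic because $m\ge1$. Each weight that occurs is rational with respect to $\Gamma$, so $\Gamma\cap\ker\lambda$ is Zariski dense in $\ker\lambda$. The condition is therefore equivalent to divisibility. ∎

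If $f$ is divisible, (F2) gives a solution $u^\circ\in\mathcal F[1/\delta]$ of $Xu^\circ=f$, determined by
$$u^\circ|_{\mathfrak a}=\sum_{\lambda\ne0}f_\lambda/\lambda.\tag{1}$$
We now study its poles.

## 4. A supply of Killing tensors

Elements of $\ker X$ correspond to Killing tensors. Put $\ell=\dim V^L$. We construct $\ell$ elements of $\ker X$ that belong to a basis of $\mathcal F$.

Let $\mathfrak n$ be the sum of the positive restricted root spaces, and let $P=L\exp\mathfrak n$. Fix a regular nilpotent $e\in\mathfrak p$. By (K4), $e=g_0e_0$ for some $g_0\in G$, where $e_0$ belongs to a triple with neutral element $h_0$.

The eigenvalues of $\operatorname{ad}h_0$ are even, and $P$ is the Jacobson–Morozov parabolic of $e_0$. Hence $G_{e_0}\subset P$ and $Pe_0$ is open in $\mathfrak n$; see [CM]. Every $y\in Ge_0\cap\mathfrak n$ satisfies $\dim Py\ge\dim P-\dim L=\dim\mathfrak n$. Thus
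$$Ge_0\cap\mathfrak n=Pe_0.\tag{2}$$

Let $\mathcal E$ and $\mathcal E_0$ be the spaces of $P$-equivariant polynomial maps to $V$ from $\mathfrak a\oplus\mathfrak n$ and from $\mathfrak n$, respectively. The next lemma is essentially known [McG, Br]; we include a proof.

**Lemma 2.** *Restriction $\mathcal E\to\mathcal E_0$ is onto. Evaluation at $e_0$ is an isomorphism $\mathcal E_0\to V^{G_{e_0}}$. Both of the latter spaces have dimension $\ell$.*

*Proof.* We use the vanishing $H^1(G\times_P\mathfrak n,\mathcal O)=0$ for $G\times_P\mathfrak n=T^*(G/P)$. This is a standard consequence of the Grauert–Riemenschneider theorem [Br]. It says that the homogeneous bundles on $G/P$ with fibres $\mathbb C[\mathfrak n]_d$ have no $H^1$.

The group $P$ acts trivially on $(\mathfrak a\oplus\mathfrak n)/\mathfrak n$. Filter $\mathbb C[\mathfrak a\oplus\mathfrak n]$ by the powers of the ideal of $\mathfrak n$. The filtration is finite in each degree, and the associated graded $P$-module is $\mathbb C[\mathfrak a]\otimes\mathbb C[\mathfrak n]$. For any finite-dimensional $P$-module $B$,
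$$(B\otimes V)^P=\big(H^0(G/P,G\times_PB)\otimes V\big)^G.$$
The vanishing of $H^1$ therefore gives $\operatorname{gr}\mathcal E=\mathbb C[\mathfrak a]\otimes\mathcal E_0$. So restriction is onto, and $\mathcal E$ is free over $\mathbb C[\mathfrak a]$ of rank $\dim\mathcal E_0$. Since $\mathfrak a_{\rm reg}+\mathfrak n\cong(P/L)\times\mathfrak a_{\rm reg}$, this rank is $\ell$.

Evaluation takes values in $V^{G_{e_0}}$ because $G_{e_0}\subset P$. It is injective because $Pe_0$ is dense.

For surjectivity, let $v\in V^{G_{e_0}}$. Adjoint orbits have even dimension, so the boundary of $Ge_0$ has codimension at least two. Hence the map $ge_0\mapsto gv$ extends to the normalization of $\overline{Ge_0}$. The dominant map $G\times_P\mathfrak n\to\overline{Ge_0}$ factors through this normalization. Pulling back and restricting to $\mathfrak n$ gives an element of $\mathcal E_0$ with value $v$ at $e_0$. ∎

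**Lemma 3.** *There are $\kappa_1,\dots,\kappa_\ell\in\ker X$ that form part of a homogeneous $R$-basis of $\mathcal F$.*

*Proof.* The map
$$\mu:G\times_P(\mathfrak a\oplus\mathfrak n)\to\mathfrak g,\qquad[g,y]\mapsto gy,$$
is proper. The nilpotent elements of $\mathfrak a\oplus\mathfrak n$ lie in $\mathfrak n$. So (2) and $G_{e_0}\subset P$ show that $\mu^{-1}(e)$ is the single point $[g_0,e_0]$.

Let $\phi\in\mathcal E$ be homogeneous, and put $\Phi[g,y]=g\phi(y)$. We have $\phi(\mathfrak a)\subset V^L$. Choose representatives $\dot\sigma\in N_K(\mathfrak a)$ of the elements $\sigma\in W$. By (F2), the formula
$$\kappa(kY)=\frac1{|W|}\sum_{\sigma\in W}k\dot\sigma\,\phi(\sigma^{-1}Y)\qquad(k\in K,\ Y\in\mathfrak a_{\rm reg})$$
defines a homogeneous element $\kappa\in\mathcal F[1/\delta]$. Since $\mathfrak a$ annihilates $V^L$, we have $X\kappa=0$.

Each value $\kappa(x)$ is an average of values of $\Phi$ on $\mu^{-1}(x)$. By properness, $\kappa$ is bounded near every point of $\mathfrak p$. Hence it is a polynomial. Properness also shows that all points of $\mu^{-1}(x)$ tend to $[g_0,e_0]$ as $x\to e$. Thus $\kappa(e)=g_0\phi(e_0)$.

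By Lemma 2, we obtain homogeneous $\kappa_1,\dots,\kappa_\ell\in\ker X$ whose values at $e$ are linearly independent. Let $R_+$ be the ideal of invariants without constant term. All elements of $R_+\mathcal F$ vanish at $e$, so the $\kappa_j$ are independent modulo $R_+\mathcal F$. The graded Nakayama lemma finishes the proof. ∎

This construction is related to Jentsch's description, based on work of Knop, of the algebra of Killing tensors through the normalization of the moment image [J]. We do not use that description.

## 5. Removing the poles along good walls

**Lemma 4.** *Let $\alpha$ be a good root and put $\mathfrak h=\ker\alpha\subset\mathfrak a$. Let $s\in\mathfrak h$ be such that every root and every weight of $V$ vanishing at $s$ vanishes on $\mathfrak h$. Put $\xi=\chi(s)$. Then the kernel of $X$ on $\mathcal F/\mathfrak m_\xi\mathcal F$ has dimension at most $\ell$.*

*Proof.* Since $\alpha$ is good, every $Y\in\mathfrak a$ with $\alpha(Y)\in\pi i\mathbb Z$ lies in $\Gamma+\mathfrak h$. Hence
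$$\{a\in A:a^\alpha=\pm1\}\subset(K\cap A)\exp\mathfrak h.\tag{3}$$

The group $G_s$ is connected, reductive and $\theta$-stable, and it centralizes $\mathfrak h$. It has the same $\mathfrak a$ and $L$ as $G$. Its restricted roots are $\pm\alpha$ and possibly $\pm2\alpha$.

Apply (K4) to $G_s$ to get a triple $(e,h,e^-)$ with $e$ regular nilpotent in $\mathfrak p_s$. The element $e+e^-$ is conjugate to $h$, so it is semisimple. After conjugating by $K_s^\circ$, we may assume that $e+e^-\in\mathfrak a$. Comparing its eigenvalues on $\mathfrak g_s$ with those given by (K4) yields $\alpha(e+e^-)=\pm2$.

Put $x=s+e$. Then $\mathfrak p_x=(\mathfrak p_s)_e$ has dimension $\dim\mathfrak a$. So $x$ is regular, and
$$\mathfrak p_x=\mathfrak h\oplus\mathbb Ce.\tag{4}$$

*Step 1: evaluation at $x$ is injective on $\mathcal F/\mathfrak m_\xi\mathcal F$.* The group $\exp\mathfrak h$ fixes $x$. So (3) gives $KA_2x=Kx$. By (K3), this orbit is dense in $\chi^{-1}(\xi)$. Now apply (F1).

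*Step 2: $G_x=K_xG_x^\circ$.* Let $C$ be the centralizer of the triple in $G_s$. It is $\theta$-stable and meets every component of $G_x=(G_s)_e$ [CM, §3.7]. It centralizes $\mathfrak h+\mathbb C(e+e^-)=\mathfrak a$, so $C\subset L$.

Write $c\in C$ as $c=za$ with $z\in Z^\circ$ and $a\in A$. Then $a^2=\theta(c)^{-1}c\in C$. The span of the triple contains an eigenvector of $\operatorname{ad}(e+e^-)$ with eigenvalue $2$. This vector lies in the root space of $\alpha$ or of $-\alpha$, and $a^2$ fixes it. Hence $a^\alpha=\pm1$.

By (3), $c\in K\exp\mathfrak h$. Since $\exp\mathfrak h\subset G_x^\circ$, we get $c\in K_xG_x^\circ$.

*Step 3.* Suppose that $w\in\mathcal F$ and $Xw\in\mathfrak m_\xi\mathcal F$. The vector $w(x)$ is fixed by $K_x$ and annihilated by $x$. It is then annihilated by the Jordan components $s$ and $e$. By the choice of $s$, it is annihilated by $\mathfrak h$.

By (4), $w(x)$ is annihilated by $\mathfrak g_x=\mathfrak k_x\oplus\mathfrak p_x$. By Step 2, it lies in $V^{G_x}=V^{(G_s)_e}$. This space has dimension $\ell$, by Lemma 2 applied to $G_s$. Step 1 completes the proof. ∎

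The irreducible factors of $\delta$ in $R$ correspond to the $W$-orbits of root hyperplanes. Let $q$ be the product of the distinct factors that correspond to bad roots. If there are no bad roots, $q=1$.

**Proposition 5.** *If $f\in\mathcal F_m$ is divisible, then $f=Xu$ for some $u\in\mathcal F[1/q]$ that is homogeneous of degree $m-1$.*

*Proof.* By Lemma 3, $\mathcal F=\bigoplus_jR\kappa_j\oplus\mathcal F'$ with $\mathcal F'$ graded and free. Let $u$ be the projection of the solution $u^\circ$ in (1) to $\mathcal F'[1/\delta]$. Then $Xu=f$.

Let $d\in R$ be the least common denominator of the coordinates of $u$, and put $w=du\in\mathcal F'$. Suppose that $d$ has an irreducible factor $p$ corresponding to a good root $\alpha$. Then $w\notin p\mathcal F'$, while $Xw=df\in p\mathcal F$.

Take a general $s\in\ker\alpha$ and put $\xi=\chi(s)$. The classes of $\kappa_1,\dots,\kappa_\ell,w$ in $\mathcal F/\mathfrak m_\xi\mathcal F$ are then linearly independent, and $X$ annihilates them all. This contradicts Lemma 4. ∎

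## 6. The bad walls

On a space of type C, choose coordinates $t_1,\dots,t_r$ on $\mathfrak a$ in which the roots are $\pm t_i\pm t_j$ for $i\ne j$, and the *long roots* $\pm2t_i$. In these coordinates $\Gamma=\pi i\mathbb Z^r$, so the long roots are bad.

**Lemma 6.** *There is an isometric splitting $M=M_1\times\dots\times M_n\times M'$, with each $M_j$ of type C, such that the bad roots are exactly the long roots of the $M_j$. If $r_j$ is the rank of $M_j$, then $r(M)=\min_j r_j$.*

*Proof.* The long roots of any direct factor of type C are bad. Conversely, let $\alpha$ be bad. Then $\alpha(\beta^\vee)$ is even for all $\beta\in\Sigma$. By the classification of root systems, the component containing $\alpha$ is $C_r$ and $\alpha$ is long. The system $BC_r$ is excluded because each of its indivisible roots has pairing $\pm1$ with some $(2t_i)^\vee$.

Let $M_1$ be the corresponding factor of the universal cover $\widetilde M=M_1\times\widetilde M''$. By $W$-invariance, all long roots of $M_1$ are bad. So the projection of $\Gamma$ to this factor lies in $\pi i\mathbb Z^r$, which is the lattice of $M_1$.

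The connected isotropy group of $\widetilde M$ fixes the discrete fibre over $o$ pointwise. It can also move any point into $\operatorname{Exp}\mathfrak a_0$. Hence this fibre is $\operatorname{Exp}\Gamma$, and it lies in $\{o_1\}\times\widetilde M''$.

Deck transformations commute with the transitive product action of the universal cover of $U$. They therefore have the form $\mathrm{id}\times\gamma$. So $M_1$ splits off from $M$, and we continue by induction. ∎

From now on, take $U$ to be the identity component of the isometry group. It splits accordingly. We have $q=q_1\cdots q_n$, where $q_j$ restricts on $\mathfrak a$ to $t_1^2\cdots t_{r_j}^2$ in the coordinates of $M_j$. Each $q_j$ is one of a set of free generators of $R$.

The next proof uses Kostant's idea of reading off degrees of equivariant polynomials from weights of a principal $\mathfrak{sl}_2$ [K].

**Proposition 7.** *Let $u\in\mathcal F[1/q]$. Suppose that $Xu\in\mathcal F$ and that $u|_{\mathfrak a}$ is a polynomial of degree at most $m-1$. If $u$ has a pole of order $k\ge1$ along $q_j$, and $r=r_j\ge2$, then*
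$$m-1\ge k(2r-2).$$

*Proof.* Take $j=1$. Write $\mathfrak g_1,\mathfrak p_1,\mathfrak a_1$ for the data of $M_1$, and $\mathfrak a=\mathfrak a_1\oplus\mathfrak a''$. Put $w=q_1^ku$. This is an element of $\mathcal F[1/(q_2\cdots q_n)]$ that is not divisible by $q_1$.

By (F1), $w$ is not identically zero on the fibre of $\chi$ through a general point
$$s=s_1+b,\qquad s_1=(0,c_2,\dots,c_r)\in\mathfrak a_1,\quad b\in\mathfrak a''.$$
Fix such a point, with the $c_i^2$ distinct and nonzero and with $b$ regular in $\mathfrak a''$.

*Step 1: a convenient regular point of this fibre.* By (K5), there is a $\theta$-stable subalgebra $\tilde{\mathfrak g}\cong\mathfrak{sp}_{2r}(\mathbb C)$ of $\mathfrak g_1$ with Cartan subalgebra $\mathfrak a_1$. Let $\widetilde K\subset K$ be the connected group with Lie algebra $\tilde{\mathfrak g}\cap\mathfrak k$.

Realize $\mathfrak{sp}_{2r}$ so that its upper triangular matrices form a Borel subalgebra. Since $\theta=-1$ on $\mathfrak a_1$, the involution $\theta|_{\tilde{\mathfrak g}}$ is the split one, with fixed algebra $\mathfrak{gl}_r$. All such involutions are conjugate. We may therefore choose the identification so that $\theta$ fixes the diagonal matrices and acts by $(-1)^d$ on their root spaces of height $d$. In this realization $\mathfrak a_1$ is not diagonal.

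Let $E$ be the sum of the simple root vectors. Write $E=E_1+E'$, where $E_1$ belongs to the first simple root and $E'$ lies in the middle block $\mathfrak{sp}_{2r-2}$. Put
$$H=\operatorname{diag}(2r-1,2r-3,\dots,1-2r),\qquad H_1=\operatorname{diag}(1,0,\dots,0,-1).$$
Then
$$H=(2r-1)H_1+H',\qquad[H,E]=2E,\qquad[H_1,E_1]=E_1,\qquad[H_1,E']=0,\tag{5}$$
where $(E',H',F')$ is a principal triple of the middle block. Let $\eta$ be a highest root vector of $\tilde{\mathfrak g}$. It belongs to a triple with neutral element $H_1$, and it commutes with $E$ and with the middle block.

By Kostant's section theorem [K], there is $y\in\mathfrak{sp}_{2r-2}$ with $[F',y]=0$ such that $E'+y$ has eigenvalues $\pm c_2,\dots,\pm c_r$ on $\mathbb C^{2r-2}$. The exponents of $\mathfrak{sp}_{2r-2}$ are odd, so $y$ is a sum of root vectors of negative odd height. Hence
$$x_1=E+y\in\mathfrak p_1.$$
This matrix is block upper triangular, with eigenvalues $0,0,\pm c_2,\dots,\pm c_r$. By (K2) for $\tilde{\mathfrak g}$, its semisimple part is $\widetilde K$-conjugate to $s_1$.

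The element $H$ is conjugate to the element $h_0$ of $\mathfrak a_1$, whose eigenvalues on $\mathfrak g_1$ are even. So $\dim(\mathfrak g_1)_E=\dim(\mathfrak g_1)_{h_0}$, which means that $E$ is regular in $\mathfrak p_1$. Since $e^{-2t}e^{t\operatorname{ad}H}x_1\to E$ as $t\to+\infty$, the element $x_1$ is regular both in $\mathfrak p_1$ and in $\tilde{\mathfrak g}$.

The algebra $\tilde{\mathfrak g}_{s_1}$ is the sum of a toral centre and a subalgebra $\mathfrak s\cong\mathfrak{sl}_2$. By regularity, the nilpotent part of $x_1$ is nonzero, and every nilpotent element of $\tilde{\mathfrak g}_{x_1}$ is a multiple of it. Since $[\eta,x_1]=0$, the nilpotent part of $x_1$ is a nonzero multiple of $\eta$.

The point $x=x_1+b$ is regular and lies in the chosen fibre. By (K3), after replacing $u$ by $T_au$ for a suitable $a\in A_2$, we may assume that
$$\nu:=w(x)\ne0.$$
This replacement preserves the hypotheses. Since $Xw=q_1^kXu$ and $q_1(x)=0$, we have $x\nu=0$.

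*Step 2: all $H_1$-weights of $\nu$ are at least $4k$.* Conjugate $x$ by $\widetilde K$ to $s+e$, where $e\in\mathfrak s\cap\mathfrak p$ is nilpotent. Choose a triple $(e,h,e^-)$ spanning $\mathfrak s$, with $h\in\mathfrak k$ and $e^-\in\mathfrak p$.

On the plane $\mathfrak s\cap\mathfrak p$, expand $w(s+z)=\sum_iw_i(z)$ into homogeneous polynomials. Each $w_i$ is equivariant under $\exp\mathbb Ch$. The line $\mathfrak s\cap\mathfrak a$ is the $t_1$-axis. On this line $w(s+z)$ vanishes to order at least $2k$ at $z=0$, because $u|_{\mathfrak a}$ is a polynomial. The translates of the line under $\exp\mathbb Ch$ are dense in the plane. Hence $w_i=0$ for $i<2k$.

By equivariance, $w_i(e)$ has $h$-weight $2i$. The vector $w(s+e)$ is annihilated by $s+e$, and hence by its nilpotent part $e$. So it is a sum of highest weight vectors of weights at least $4k$. By $\mathfrak{sl}_2$ theory, this is equivalent to
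$$w(s+e)\in\ker e\cap e^{4k}V.$$
Conjugating back gives $\nu\in\ker\eta\cap\eta^{4k}V$. The same equivalence, applied to the triple of $\eta$, proves the claim.

*Step 3: all $H$-weights of $\nu$ are at most $2d$, where $d=m-1+2rk$.* The polynomial $z\mapsto w(z+b)$ on $\mathfrak p_1$ is equivariant under the isotropy group of $M_1$. Its homogeneous components are therefore determined by their restrictions to $\mathfrak a_1$. So its degree is at most $d$. Since $H\in\mathfrak k$,
$$e^{tH}\nu=w(e^{t\operatorname{ad}H}x_1+b)=O(e^{2dt})\qquad(t\to+\infty).$$
This proves the claim.

*Step 4: comparison.* Let $\nu'$ be the nonzero component of $\nu$ of largest $H$-weight, and call this weight $J$. The elements $E$, $y$ and $b$ respectively raise, lower and preserve $H$-weights. So $(E+y+b)\nu=0$ gives $E\nu'=0$.

Let $\nu''$ be the nonzero component of $\nu'$ of smallest $H_1$-weight, and call this weight $J_1$. By (5), $E'\nu''=0$. Hence the $H'$-weight of $\nu''$, which is $J-(2r-1)J_1$, is nonnegative. Steps 2 and 3 now give
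$$2(m-1+2rk)\ge J\ge(2r-1)J_1\ge4k(2r-1).$$
This is the inequality $m-1\ge k(2r-2)$. ∎

## 7. Proof of the Theorem

Put $a_j=\exp\big(\tfrac{\pi i}2(1,\dots,1)\big)$ in the coordinates of $M_j$. Then $a_j\in A_2\cap U$. Its square is central and lies in $K_0$, so it is trivial because $U$ acts effectively. Hence $\theta(a_j)=a_j$, and the operators $\tau_j=T_{a_j}$ are commuting involutions. By (F3), they preserve divisibility.

We use the following observation twice.

**(O)** Suppose that $Xu=f$ and $\tau_jf=-f$. Then $\tilde u=\frac12(u-\tau_ju)$ satisfies $X\tilde u=f$ and
$$\tilde u|_{\mathfrak a}=\sum_{\lambda\ne0}f_\lambda/\lambda.$$

Indeed, $a_j$ acts trivially on the zero-weight space, so $\tilde u|_{\mathfrak a}$ has no zero-weight component. The equation $X\tilde u=f$ determines all its other components.

### Proof of (a)

There is nothing to prove if $r(M)=1$, so assume that all $r_j\ge2$. Let $m\geq1$ be arbitrary for now, and let $f\in\mathcal F_m$ be divisible. We claim that $f=Xu$ for some $u\in\mathcal F[1/q]$ whose pole orders $k_j$ along the $q_j$ satisfy
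$$k_j\le\frac{m-1}{2r_j-2}.\tag{6}$$
We may assume that $f$ is a joint eigenvector of the $\tau_j$.

Suppose first that all $\tau_j$ fix $f$. Then $f$ is equivariant under the group $\widehat K_0\subset U^\theta$ generated by $K_0$ and the $a_j$. The lattice of $(U,\widehat K_0)$ contains the vectors $\frac{\pi i}2(1,\dots,1)$, so this pair has no bad roots. Proposition 5, applied to this pair, gives a polynomial solution $u$.

Suppose instead that $\tau_jf=-f$ for some $j$. Proposition 5 and (O) give a solution $u\in\mathcal F[1/q]$ whose restriction to $\mathfrak a$ is a polynomial of degree $m-1$. Proposition 7 gives (6). This proves the claim.

If $m\le2r(M)-2$, then (6) forces all $k_j=0$. So $f\in X\mathcal F_{m-1}$. This holds for every $V$, and Lemma 1 gives $\mathcal N^m(M)=0$. ∎

### Proof of (c)

By (a), we may assume that $r(M)<\infty$. Put $Q=q^m$, and regard it as a parallel tensor on $M$, of order $N$ say. By (6), every $U$-finite $\varphi\in\mathcal Z^m$ satisfies $Q\varphi=D\psi$ for some $\psi\in\mathcal S^{N+m-1}$.

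Since $D$ commutes with multiplication by $Q$, it induces a differential operator between sections of quotient bundles,
$$\overline D:\mathcal S^{N+m-1}/Q\mathcal S^{m-1}\to\mathcal S^{N+m}/Q\mathcal S^m.$$
Its symbol at a real covector $\zeta\ne0$ is multiplication by $\zeta$ in $\mathbb C[\mathfrak p]/(Q)$.

This symbol is injective. Otherwise $\zeta$ would divide some $q_j$. The connected compact isotropy group of $M_j$ would then preserve the line $\mathbb R\zeta$ and so fix $\zeta$, contrary to irreducibility.

As $M$ is compact, $\ker\overline D$ is therefore finite-dimensional. The map $[\psi]\mapsto[D\psi/Q]$ from $\ker\overline D$ to $\mathcal S^m/D\mathcal S^{m-1}$ is well defined. Its image contains all $U$-finite vectors of $\mathcal N^m(M)$. These vectors are dense, so $\mathcal N^m(M)$ is finite-dimensional. ∎

### Proof of (b)

A zero-energy tensor of order $m\ge1$ on a direct factor pulls back to a zero-energy tensor on the product. If the pullback is potential, then so is its restriction to the totally geodesic factor. We may therefore assume that $M$ itself is of type C and rank $r$, with $m\ge2r-1$.

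By the Cartan–Helgason theorem [H2, Ch. V, §4], there is an irreducible module $V'$ with highest $\mathfrak a$-weight $2t_1$ such that $(V')^K=\mathbb Cv$ and $v_{2t_1}\ne0$.

The weights occurring in $v$ lie in $\bigoplus_i2\mathbb Zt_i$, because $\exp\Gamma$ fixes $v$. They also lie in the convex hull of the $\pm2t_i$. So they are among $0$ and the $\pm2t_i$. The element $a_1$ preserves the line $\mathbb Cv$ and acts by $-1$ on $v_{2t_1}$. Hence $a_1v=-v$, and $v$ has no zero-weight component.

Let $\nabla q:\mathfrak p\to\mathfrak p$ be the gradient of $q$ with respect to the Killing form. It has degree $2r-1$. Put $V=V'\otimes\mathfrak g^{\otimes(m-2r+2)}$, and define
$$\kappa(x)=\nabla q(x)\otimes x^{\otimes(m-2r+1)},\qquad f(x)=v\otimes\kappa(x).$$
Then $f\in\mathcal F_m$.

On $\mathfrak a$, the vector $\nabla q$ lies in $\mathfrak a$ and is the gradient of $t_1^2\cdots t_r^2$. So $\kappa|_{\mathfrak a}$ has weight zero and is divisible by every $t_i$. It follows that $f$ is divisible and that $\tau_1f=-f$.

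Suppose that $f=Xu$ with $u$ polynomial. By (O) and (F2), we may take $u=\omega\otimes\kappa$, where $\omega:\mathfrak p\dashrightarrow V'$ is the equivariant rational map with
$$\omega|_{\mathfrak a}=\sum_{\lambda\ne0}v_\lambda/\lambda.$$
Thus $\omega$ is regular wherever $\kappa\ne0$.

The zero set of $\kappa$ is that of $\nabla q$. By Euler's identity, it lies in the hypersurface $\{q=0\}$. It contains no regular element, because $q$ is one of the coordinates of $\chi$ and $\chi$ is a submersion at regular elements. By (K3), regular elements are dense in $\{q=0\}$. So the zero set of $\kappa$ has codimension at least two.

Hence $\omega$ is a polynomial. This is impossible, since $\omega$ is nonzero and homogeneous of degree $-1$. By Lemma 1, $\mathcal N^m(M)\ne0$. ∎
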